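\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Tight worst-case bounds for Shellsort networks\\ and for Shellsort with linear-time passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Shellsort network on $N$ inputs has size $\Omega(N\log^2N)$, whatever its gaps and their order. Pratt's network of 1972 is therefore optimal up to a constant factor. We then show that Pratt's bound can be beaten if a pass need not finish sorting its chains: there is a fixed sequence of $O((\log N/\log\log N)^2)$ linear-time passes, with one gap per pass and nearly decreasing gaps, which sorts every input. This is optimal for such algorithms. For ordinary Shellsort with $p$ passes we show that the best possible worst-case time is $N^{1+(1+o(1))/\sqrt p}$ whenever $p\to\infty$ and $p=o((\log N/\log\log N)^2)$.
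\end{abstract}

\section{Introduction}

The best known worst-case bound for Shellsort \cite{Shell} is due to Pratt \cite{Pratt}. With the gaps $2^a3^b$ every pass can be done by $O(N)$ fixed compare-exchanges, which gives both an algorithm and a sorting network of cost $O(N\log^2N)$. Cypher \cite{Cypher} proved that a Shellsort network with decreasing gaps has size $\Omega(N\log^2N/\log\log N)$. Plaxton, Poonen and Suel \cite{PPS,Poonen,PS} proved the bound $\Omega(N(\log N/\log\log N)^2)$ for networks and for the algorithm, with gaps in any order. Poonen's argument also applies to variants that do only linear work in each pass, such as the shaker sort of Incerpi and Sedgewick \cite{IS87}. To our knowledge, the distance between these lower bounds and Pratt's upper bound has not been reduced since, for networks, for the algorithm or for these variants.

When only $p$ passes are allowed, the optimal worst-case time is $N^{1+\Theta(1/\sqrt p)}$ for $p$ up to about $(\log N/\log\log N)^2$ \cite{IS85,Poonen,PS}. The constants in the upper and lower bounds differ, so the two bounds on the time per key are a power apart.

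Recently Du and Wan \cite{DW} showed that the optimal \emph{average} time is $\Theta(N\log N)$; see also \cite{Yu}. For the worst case, Zang \cite{Zang} obtained lower bounds from a real number $\theta$ such that $\theta h$ is nearly an integer for all large gaps $h$, and applied them to Tokuda's sequence. Zhao and Ni \cite{ZN} applied this idea to prefixes of an arbitrary decreasing sequence. Neither paper improves the general bounds above.

In this paper we obtain three sharp results.
\begin{itemize}
\item The smallest Shellsort network has size $\Theta(N\log^2N)$ (theorem 2).
\item The constant in the exponent of the $p$-pass trade-off is $1$ (theorem 3).
\item If passes may stop early and the gaps are nearly decreasing, the optimal worst-case time is $\Theta(N(\log N/\log\log N)^2)$ (theorems 4 and 5).
\end{itemize}
We do not determine the optimal worst-case time of ordinary Shellsort with an unrestricted number of passes. Theorem 2 does show that Pratt's bound for it cannot be improved by bounding each pass separately. The constants in theorem 5 are far too large for practical use.

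The lower bounds start from Zang's frequency $\theta$. We use it to build an input on which the early passes do nothing, as the inputs of \cite{Poonen,PS} are designed to do. The new step is to charge a pass only for the scales at which it is the first to disturb such an input, and then to integrate over all scales. For the upper bound we show that, on a single zero-one input, few passes can find much to do. We borrow from Ajtai, Koml\'os and Szemer\'edi \cite{AKS} the general plan of sorting approximately with expanders while keeping track of the keys left behind. Their network, and Goodrich's Shellsort-inspired zig-zag sort \cite{Goodrich}, have size $O(N\log N)$, but they are not built from passes with a single gap. Plaxton's hypercubic network \cite{Plaxton} has nearly logarithmic depth, but may exchange keys that are already in order.

\subsection{Notations}

Positions are numbered $0,\dots,N-1$, and $N$ is assumed to be large. We write $\log$ for $\log_2$, and $\|t\|$ for the distance from $t$ to the nearest integer. An \emph{$h$-chain} is a residue class of positions modulo $h$. An \emph{$h$-inversion} is an inverted pair of keys in the same $h$-chain, and an array with none is \emph{$h$-sorted}. A \emph{compare-exchange with gap $h$} swaps the keys at two positions $x$ and $x+h$ if they are inverted.

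\begin{definition}
A gap sequence is a sequence $L=(h_1,\dots,h_p)$ of positive integers, in any order, which contains $1$. Pass $k$ of Shellsort applies insertion sort to every $h_k$-chain, and so makes one swap for each $h_k$-inversion. Let $M_k$ be the maximum over all inputs of the number of swaps in pass $k$. Let $T_p(N)$ be the least worst-case number of comparisons of Shellsort with at most $p$ gaps.
\end{definition}

\begin{definition}
A partial Shellsort with gap sequence $L$ is an algorithm that sorts every input in $p$ passes, where pass $k$ is any sequence of compare-exchanges with gap $h_k$, possibly depending on the data. Its running time is $pN$ plus the number of compare-exchanges. It is a Shellsort network if its compare-exchanges are fixed in advance and pass $k$ always leaves the array $h_k$-sorted. The size of a network is its number of compare-exchanges.
\end{definition}

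Requiring the gap $1$ is no restriction, since no other gap can repair an exchange of two adjacent keys in a sorted array.

\begin{definition}
A gap sequence is $c$-nearly decreasing if $h_k\le h_l\log^cN$ whenever $l<k$.
\end{definition}

\begin{definition}
A shaker pass with gap $h$ on an interval applies the compare-exchange to every pair $(x,x+h)$ in the interval, first in increasing and then in decreasing order of $x$. We write $S(h,n)$ for the pass that does this in each of the segments $[0,n),[n,2n),\dots$ of the array. It has at most $2N$ compare-exchanges.
\end{definition}

\section{Main Results}

We begin with an inequality that constrains the costs of all the passes together.

\begin{theorem}
For every gap sequence,
\begin{align}\label{eq:main}
\sum_{k=1}^p\left(\ln^2\Big(2+\frac{100M_k}{N}\Big)-\ln^22\right)\ \ge\ \ln^2\frac N2 .
\end{align}
\end{theorem}

The proof has two parts, and the first supplies the inputs. Fix a real $\theta$ and an amplitude $2<A\le N$. For $\phi\in[0,1)$, let $\sigma_\phi$ be the permutation with the same relative order as the numbers
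\[
x+A\|\theta x+\phi\|\qquad(0\le x<N),
\]
with ties broken by position.

\begin{lemma}\label{lem:wave}
If $\|\theta h\|\le h/A$, then every $\sigma_\phi$ is $h$-sorted. If $\|\theta h\|>h/A$, then some $\sigma_\phi$ has at least $N(A/h-2)/100$ $h$-inversions.
\end{lemma}

\begin{proof}
The first statement is the triangle inequality. For the second, choose $\phi$ uniformly at random.

Let $d$ be a positive integer with $\beta=\|\theta d\|>d/A$. On the circle, the function $\psi\mapsto\|\psi\|-\|\psi+\theta d\|$ equals $\beta$ on one arc of length $1/2-\beta$ and $-\beta$ on another, and it has slope $\pm2$ in between. It therefore exceeds $d/A$ on a set of measure $1/2-d/A$. So each pair of positions $(x,x+d)$ is inverted with probability $1/2-d/A$.

Put $a=A/h$ and $\alpha=\|\theta h\|$, so that $1/a<\alpha\le1/2$. If $a\le8$, the choice $d=h$ gives an expected number of $h$-inversions of at least $(N/2)(1/2-1/a)\ge N(a-2)/32$.

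If $a>8$, let $J=\lfloor a/8\rfloor\ge a/16$, and call $j\in\{1,\dots,J\}$ \emph{good} if $\|j\theta h\|>j/a$. Put $j_0=\lfloor1/(2\alpha)\rfloor$. Every $j\le j_0$ in this range is good, and $\|j_0\theta h\|>1/4$. If $j$ is not good, then $\|j\theta h\|\le1/8$, so $\|(j-j_0)\theta h\|>1/8$ and $j-j_0$ is good. Hence at least $J/2$ values are good. Each gives at least $7N/8$ pairs at distance $jh$, and each such pair is inverted with probability at least $3/8$. The expectation is at least $21aN/2048>aN/100$.
\end{proof}

Call pass $k$ \emph{critical at $A$}, where $2<A\le N$, if there is a $\theta$ with
\begin{align}\label{eq:critical}
\|\theta h_l\|\le h_l/A\quad\text{for all }l<k,\qquad\text{and}\qquad\|\theta h_k\|>h_k/A .
\end{align}
This forces $A>2h_k$. Let $a_k$ be the supremum of $A/h_k$ over the amplitudes at which pass $k$ is critical, and let $a_k=2$ if there are none.

\begin{lemma}\label{lem:scales}
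For every gap sequence, $\sum_k(\ln^2a_k-\ln^22)\ge\ln^2(N/2)$.
\end{lemma}

\begin{proof}
Fix $A$, let $I(A)$ be the set of passes critical at $A$, and put
\[
E=\{\theta\in\mathbb R/\mathbb Z:\ \|\theta h_k\|\le h_k/A\text{ for all }k\in I(A)\}.
\]
Every $\theta\in E$ satisfies this inequality for \emph{all} $k$, because the first $k$ at which it failed would be critical. One of the gaps is $1$, so $E$ has measure at most $2/A$.

On the other hand, $E$ has measure at least $\prod_{k\in I(A)}h_k/A$. This is the standard bound for Bohr sets \cite{TV}. Indeed, by averaging, some box with sides $h_k/A$ in the torus $(\mathbb R/\mathbb Z)^{I(A)}$ contains $(\theta h_k)_k$ for a set of $\theta$ of at least this measure. Subtracting one element of that set from all of them gives a subset of $E$. Therefore
\[
\sum_{k\in I(A)}\ln\frac A{h_k}\ \ge\ \ln\frac A2 .
\]
Integrate against $dA/A$ over $2<A\le N$. The right side gives $\frac12\ln^2(N/2)$. Pass $k$ appears on the left only when $2<A/h_k\le a_k$, so it contributes at most $\frac12(\ln^2a_k-\ln^22)$.
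\end{proof}

\begin{proof}[Proof of theorem 1]
Suppose that \eqref{eq:critical} holds. By lemma \ref{lem:wave}, the first $k-1$ passes leave every $\sigma_\phi$ unchanged, and pass $k$ makes at least $N(A/h_k-2)/100$ swaps on one of them. Thus $a_k\le2+100M_k/N$, and lemma \ref{lem:scales} gives \eqref{eq:main}.
\end{proof}

The optimality of Pratt's network follows at once.

\begin{theorem}
For every gap sequence, $\sum_kM_k\ge\frac1{100}N\ln^2(N/2)$. Every Shellsort network has at least this size. Hence the smallest Shellsort network has size $\Theta(N\log^2N)$.
\end{theorem}

\begin{proof}
The derivative of $\ln^2t$ is at most $2/e<1$, so the $k$th term of \eqref{eq:main} is at most $100M_k/N$. After each pass, a Shellsort network holds the same array as Shellsort does. A compare-exchange with gap $h_k$ removes at most one $h_k$-inversion, so pass $k$ of the network contains at least $M_k$ of them. The upper bound is Pratt's \cite{Pratt}.
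\end{proof}

The constant on the right of \eqref{eq:main} also gives the correct exponent for ordinary Shellsort with a limited number of passes.

\begin{theorem}
Uniformly for $9\le p\le\log^2N$,
\[
\Omega\big(N^{1+1/\sqrt p}\big)\ \le\ T_p(N)\ \le\ N^{1+1/(\sqrt p-2)}(\log N)^{O(1)},
\]
and the upper bound holds for a strictly decreasing gap sequence. In particular, $T_p(N)=N^{1+(1+o(1))/\sqrt p}$ if $p\to\infty$ and $p=o((\log N/\log\log N)^2)$.
\end{theorem}

\begin{proof}
By \eqref{eq:main}, some pass has $2+100M_k/N\ge(N/2)^{1/\sqrt p}$. The worst-case number of comparisons is at least $\max(M_k,N-1)$, which gives the lower bound. The upper bound uses random primes as gaps and is proved in the appendix.
\end{proof}

We now turn to passes that may stop early. The proof of theorem 2 no longer applies, since a pass can leave its inversions to later passes. What survives is a bound of the same order as that of Plaxton, Poonen and Suel.

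\begin{theorem}
For every fixed $c\ge0$, a partial Shellsort with $c$-nearly decreasing gaps has worst-case running time $\Omega(N(\log N/\log\log N)^2)$.
\end{theorem}

\begin{proof}
If $a_k\le\log^{c+3}N$ for all $k$, then $p=\Omega((\log N/\log\log N)^2)$ by lemma \ref{lem:scales}. Otherwise \eqref{eq:critical} holds for some $k,\theta,A$ with $A>h_k\log^{c+3}N$. Then $\|\theta\|\ge\|\theta h_k\|/h_k>1/A$. By lemma \ref{lem:wave} with $h=1$, some $\sigma_\phi$ has at least $N(A-2)/100$ inversions, and the first $k-1$ passes do not change it. A swap at distance $h$ removes fewer than $2h$ inversions, and all remaining gaps are at most $h_k\log^cN$. So $\Omega(N\log^3N)$ swaps are needed.
\end{proof}

Our last theorem shows that this bound is attained, even by passes that are fixed in advance.

\begin{theorem}
There is a sequence of $O((\log N/\log\log N)^2)$ passes of the form $S(h,n)$, with $12$-nearly decreasing gaps, which sorts every array of length $N$. Its running time is $O(N(\log N/\log\log N)^2)$.
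\end{theorem}

The rest of this section proves theorem 5. By the zero-one principle \cite{Knuth}, it suffices to sort arrays of zeros and ones. Put
\[
R=\lceil\log N\rceil,\qquad K=\lfloor R^{1/20}\rfloor,\qquad\epsilon=K^{-1/2},\qquad m=\lceil12R/\log K\rceil .
\]
Then $m=\Theta(\log N/\log\log N)$, so $m\ge K^{10}$ and $m=o(R)$. We first show that $O(m)$ passes shrink the unsorted part of an array by a power of $R$, apart from a few stray entries. We then show how to collect the stray entries.

A \emph{string} is a function $f:\mathbb Z\to\{0,1\}$ that is $0$ far to the left and $1$ far to the right. We view the contents of an interval as a string by adding zeros on the left and ones on the right. The \emph{threshold} of $f$ is the integer $\tau$ for which the number of zeros at positions $\ge\tau$ equals the number of ones at positions $<\tau$. These zeros and ones are \emph{misplaced}, and $D(f)$ is the number of misplaced zeros.

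A string has \emph{width at most $w$} if, for some real $x_0$, it is $0$ for $x<x_0$ and $1$ for $x\ge x_0+w$. Let $d_w(f)$ be the Hamming distance from $f$ to the nearest such string. Thus $d_0(f)$ is the distance to the nearest sorted string. Pairing misplaced zeros with misplaced ones gives disjoint inversions, so
\begin{align}\label{eq:D}
D(f)\le d_0(f)\le2D(f),\qquad\text{and also}\qquad d_w(f)\le d_0(f)\le d_w(f)+w .
\end{align}
Finally, let $V_h(f)$ be the number of $x$ with $f(x)=1$ and $f(x+h)=0$.

\begin{lemma}\label{lem:shaker}
A shaker pass exchanges the first one and the last zero of each unsorted chain, and changes nothing else. Applied to two strings, it does not increase their Hamming distance. Whatever its gap, it does not increase $d_0$ or any $V_h$.
\end{lemma}

\begin{proof}
An unsorted chain has the form $0^a1z01^b$ for some word $z$. The increasing sweep turns it into $0^az01^{b+1}$, and the decreasing sweep turns this into $0^{a+1}z1^{b+1}$. So the result is the same on every interval containing all the inversions, and the pass is an operation on strings that commutes with translations.

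Apply one compare-exchange to two pairs of bits $(a,b)$ and $(a',b')$. Afterwards, the number of places where the first pair has a one and the second has a zero is $\max(0,a+b-a'-b')$. This is the least value possible for pairs with these sums. Hence a pass does not increase $|\{x:f(x)=1,\ \tilde f(x)=0\}|$ for any strings $f,\tilde f$. This gives the claim about Hamming distance. Taking $\tilde f$ sorted gives the claim about $d_0$, and taking $\tilde f(x)=f(x+h)$ gives the claim about $V_h$.
\end{proof}

The gaps will come from a weakly expanding random Cayley graph, found by the usual character argument (compare \cite{AR}).

\begin{lemma}\label{lem:expander}
For every prime $u$ with $K\le u\le N^2$ there are $e_1,\dots,e_m\in\{0,\dots,u-1\}$ such that every $Y\subseteq\mathbb Z_u$ satisfies
\[
\frac1m\sum_{k=1}^m|Y\setminus(Y+e_k)|\ \ge\ \frac{\min(|Y|,u-|Y|)}{K^2}.
\]
\end{lemma}

\begin{proof}
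Choose the $e_k$ independently and uniformly. For $a\ne0$ in $\mathbb Z_u$, the event $\|ae_k/u\|<1/K$ has probability at most $3/K$. It occurs for at least half of the $k$ with probability at most $2^m(3/K)^{m/2}\le K^{-m/4}\le N^{-3}$. So with probability at least $1-1/N$ this happens for no $a\ne0$. Since $1-\cos2\pi t\ge8\|t\|^2$, the average over $k$ of $1-\cos(2\pi ae_k/u)$ is then at least $4/K^2$ for every $a\neq0$. Write $\widehat Y(a)=\sum_{y\in Y}e^{2\pi iay/u}$. The lemma follows from Parseval's identity in the forms
\[
|Y\setminus(Y+e)|=\frac1u\sum_{a\ne0}|\widehat Y(a)|^2\Big(1-\cos\frac{2\pi ae}u\Big),\qquad
\frac1u\sum_{a\ne0}|\widehat Y(a)|^2=\frac{|Y|(u-|Y|)}u.\qedhere
\]
\end{proof}

The saving over Pratt's bound comes from the next lemma. A single shaker pass may leave its chains far from sorted. However, the total movement available is small, so this can happen for only a few of the $m$ gaps.

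\begin{lemma}\label{lem:shrink}
For every $0<w\le N^2$ there is a sequence of at most $2m$ gaps in $[w/R,\max(w,1)]$ whose shaker passes turn every string $f$ of width at most $w$ into a string $f'$ with $d_{w/K}(f')\le d_0(f)/K$.
\end{lemma}

\begin{proof}
If $w\le m$, then $m$ passes with gap $1$ sort $f$. Otherwise choose a prime $u\in[w/K^6,2w/K^6]$, and take $e_1,\dots,e_m$ from lemma \ref{lem:expander}. Use the gaps $h_k=u+e_k$, followed by $K^6$ copies of the gap $u$. A $u$-chain has at most $K^6$ positions in the unsorted window, so $f'$ is $u$-sorted. Write $d=d_0(f)$.

Over all the passes, the sum of the positions of the zeros in the window falls by at most $D(f)w\le dw$. By lemma \ref{lem:shaker}, pass $k$ lowers it by at least $h_k$ times the value of $V_{h_k}$ just before that pass, and $V_{h_k}$ never increases. Hence
\begin{align}\label{eq:budget}
\sum_{k=1}^mV_{h_k}(f')\le dw/u\le K^6d .
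\end{align}

Cut $\mathbb Z$ into rows $[yu,(y+1)u)$, and let $Y_y\subseteq\mathbb Z_u$ be the set of residues of the zeros of $f'$ in row $y$. Since $f'$ is $u$-sorted, $Y_y\supseteq Y_{y+1}$. Suppose that $x$ lies in row $y+2$ and its residue is in $Y_{y+2}\setminus(Y_y+e_k)$. Then $f'(x)=0$. Also $f'(x-h_k)=1$, because $x-h_k$ lies in row $y$ or $y+1$ and its residue is not in $Y_y$. Thus
\begin{align}\label{eq:rows}
\sum_y|Y_{y+2}\setminus(Y_y+e_k)|\le V_{h_k}(f').
\end{align}
Put $s_y=\min(|Y_y|,u-|Y_y|)$. Lemma \ref{lem:expander} gives
\begin{align}\label{eq:row}
\frac{s_y}{K^2}\le|Y_y|-|Y_{y+2}|+\frac1m\sum_k|Y_{y+2}\setminus(Y_y+e_k)| .
\end{align}

Renumber the rows so that row $0$ is the first with $|Y_y|\le u/2$. Then $s_y$ is nonincreasing for $y\ge0$ and nondecreasing for $y\le-1$. A sorted string is constant on all rows but one, so the sum of $s_y$ over all rows but one is at most $d_0(f')\le d$. With $j=K^4$, it follows that $s_j\le d/j$ and $s_{-j-1}\le d/j$.

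Sum \eqref{eq:row} over the outer rows $y\ge j$ and $y\le-j-3$. The terms $|Y_y|-|Y_{y+2}|$ telescope to $s_j+s_{j+1}+s_{-j-1}+s_{-j-2}\le4d/j$. By \eqref{eq:budget} and \eqref{eq:rows}, the sum of $s_y$ over the outer rows is at most
\[
K^2\Big(\frac{4d}{K^4}+\frac{K^6d}m\Big)\le\frac dK .
\]
Changing the minority entries of these rows gives a string of width at most $(2j+2)u\le w/K$.
\end{proof}

\begin{lemma}\label{lem:cascade}
For every $1\le w\le N^2$ there is a sequence $G(w)$ of $O(m)$ gaps in $[w/R^9,w]$ whose shaker passes turn every string $f$ into a string $f'$ with
\[
d_{w/R^8}(f')\le d_w(f)+\epsilon\,d_0(f).
\]
\end{lemma}

\begin{proof}
Let $\tilde f$ be a nearest string to $f$ of width at most $w$. Then $d_0(\tilde f)\le d_0(f)+d_w(f)\le2d_0(f)$. Apply the passes of lemma \ref{lem:shrink} to both strings. Their distance does not increase, so the image of $f$ has $d_{w/K}\le d_w(f)+2d_0(f)/K$. Do this with the parameters $w,w/K,w/K^2,\dots$ for as long as they exceed $w/R^8$. There are $O(1)$ steps and $d_0$ never increases, so the added terms total $O(d_0(f)/K)\le\epsilon\,d_0(f)$.
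\end{proof}

We can now describe the algorithm. Let $N'\le N^2$ be the least power of $R$ with $N'\ge NR^6$, and pad the array to length $N'$ with ones on the right. These ones never move, so compare-exchanges that touch them may be deleted. For each \emph{scale} $n=N',N'/R,\dots,R^6$ in turn, put
\[
v=n/R^2,\qquad\lambda=n/R^5,\qquad g=(R+1)\lambda,
\]
and perform the following \emph{round} $100$ times.
\begin{enumerate}
\item Run $S(h,n)$ for the gaps $h$ of $G(n)$.
\item Run $S(g,nR^i)$ for $i=1,2,\dots$, as long as $nR^i\le N'$.
\item Run $S(h,N')$ for the gaps $h$ of $G(2v)$.
\end{enumerate}
Call the intervals $[bn,(b+1)n)$ \emph{blocks}. Step 1 pushes most stray zeros to the left ends of their blocks. There they lie in different $g$-chains, which lets step 2 carry them towards the threshold. Step 3 reduces the disorder near the threshold.

To measure progress we give weights to the misplaced entries. Let $\tau$ be the threshold of the whole array, and let $b_0=\lfloor\tau/n\rfloor$. The \emph{parent} of an integer $b>0$ is obtained by replacing its last nonzero digit in base $R$ by $0$. Its \emph{ancestors} are its parent, the parent of its parent, and so on. For $b\ge b_0$ put
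\[
\omega(b)=K^{\text{number of ancestors of $b$ greater than $b_0$}} .
\]
The parent of $b+1$ is either $b$ or an ancestor of $b$. Hence
\begin{align}\label{eq:weights}
\omega(b_0)=\omega(b_0+1)=1,\qquad\omega(b+1)\le K\omega(b).
\end{align}
A position $x\ge\tau$ in block $b$ has \emph{weight} $\omega(b)$, and so does a zero at that position. Let $\Phi_r$ be the total weight of the zeros at positions $\ge\tau+r$, and write $\Phi=\Phi_0$.

Reversing the padded array and exchanging zeros with ones commutes with all our passes, by lemma \ref{lem:shaker}. We use this symmetry to give weights to the misplaced ones, and every estimate below for zeros holds equally for ones. Let $\Psi$ be the total weight of the misplaced entries of both kinds. It is at least their number.

A zero that moves left can gain weight. The next lemma shows that the total gain is negligible. Fix $r\le n$, and consider a pass $S(h,nR^i)$ with $i\ge0$. A position $x$ in a segment starting at $s$ is \emph{crowded} if $x-r\ge\max(s,\tau)$ and, before the pass, every position of its $h$-chain in $[x-r,x)$ holds a zero. Following lemma \ref{lem:shaker}, we regard the pass as moving the last zero of each unsorted chain of a segment to the position of its first one.

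\begin{lemma}\label{lem:crowded}
Let $r\le n$, and run at most $R$ passes of the form $S(h,nR^i)$, each with $h\le2r/R^2$.
\begin{enumerate}
\item[(i)] A zero that moves to an uncrowded position does not gain weight. If it starts outside the first block of its segment, it either lands below $\tau+r$ or has its weight divided by at least $K$.
\item[(ii)] $\Phi$ never exceeds twice its initial value. If in each pass we pick at most one crowded position from each chain of each segment, the total weight picked is at most $\epsilon$ times the initial value of $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The zero lands on the first one of its chain. If this position is uncrowded, it lies below $\max(s,\tau)+r$. If $s\le\tau$, the zero is now below $\tau+r$, so it has weight $1$ or is no longer misplaced. If $s>\tau$, it is now in the first block of the segment. The index of that block exceeds $b_0$ and is an ancestor of every other block index in the segment. This proves (i).

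A crowded position is preceded in its chain and segment by $\lfloor r/h\rfloor\ge R^2/4$ misplaced zeros, all in the same or the previous block. By \eqref{eq:weights}, each has at least $1/K$ times its weight. So the weight picked in one pass is at most $4K/R^2$ times the current value of $\Phi$. Together with (i), this shows that a pass multiplies $\Phi$ by at most $1+4K/R^2$. Since $(1+4K/R^2)^R\le2$ and $8K/R\le\epsilon$, we obtain (ii).
\end{proof}

\begin{lemma}\label{lem:round}
If a round at scale $n$ starts with total weight $\Psi\le n/R^6$, it ends with total weight at most $24\epsilon\Psi+2n/R^9$.
\end{lemma}

\begin{proof}
Throughout, $\Psi$ denotes the value at the start of the round.

\emph{Step 1.} Zeros stay in their blocks and only move left, so $\Phi\le\Psi$ afterwards. Consider a block $b\ge b_0$. Let $t=\max(bn,\tau)$, and let $D_b\le n/R^6$ be the initial number of misplaced entries of either kind in the block. As a string, the block has width at most $n$, and it stays within distance $D_b$ of the sorted string with threshold $t$. By lemma \ref{lem:cascade}, it ends within distance $\epsilon D_b$ of a string of width at most $n/R^8$. That string is within distance $2D_b$ of the same sorted string, so its window starts no later than $t+2D_b$. Since $2D_b+n/R^8\le\lambda$, at most $\epsilon D_b$ zeros of the block end at positions $\ge t+\lambda$.

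After step 1, call a zero \emph{regular} if its position is at least $\tau+v$ and is among the first $\lambda$ positions of a block $b>b_0$. We have shown that the other zeros counted by $\Phi_v$ have total weight at most $\epsilon\sum_b\omega(b)D_b\le\epsilon\Psi$.

\emph{Step 2.} Since $g\le2v/R^2$, lemma \ref{lem:crowded} applies with $r=v$. Say that a regular zero at position $x$ in block $b$ has \emph{level} $i$ if $R^{i-1}$ is the largest power of $R$ dividing $b$. In passes $1,\dots,i-1$ of this step, block $b$ is the first of its segment. As $\lambda<g$, the position $x$ is then the first of its chain. So $x$ still holds a zero when pass $i$ begins.

Let $s$ be the start of the segment containing $x$ in pass $i$. Then
\[
x=s+aR^{i-1}n+y\qquad\text{with }1\le a<R\text{ and }0\le y<\lambda .
\]
We have $R^{i-1}n=R^{i+4}\lambda\equiv(-1)^i\lambda\pmod g$, so $x\bmod g$ determines $a$ and $y$. Thus the regular zeros of level $i$ in one segment lie in different chains.

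If the chain of $x$ is sorted, then $x$ is crowded, and we regard its zero as moving from $x$ to $x$. Otherwise the last zero of the chain moves. That zero starts at or beyond $x$, and hence outside the first block. Its weight is at least $\omega(b)$, because the parent of $b$ is $s/n$, which is an ancestor of every other block index in the segment. In both cases lemma \ref{lem:crowded}(i) shows that this chain lowers $\Phi_v$ by at least $(1-1/K)\omega(b)$, minus the weight of the landing position if that is crowded. Any other chain raises $\Phi_v$ by at most the weight of a crowded landing position.

Every regular zero is counted in exactly one pass. Summing over the passes and using lemma \ref{lem:crowded}(ii), we find that after step 2
\begin{align}\label{eq:far}
\Phi_v\le\epsilon\Psi+\Psi/K+\epsilon\Psi\le3\epsilon\Psi,\qquad\Phi\le2\Psi .
\end{align}

\emph{Step 3.} By \eqref{eq:far} and its counterpart for ones, the array now has $d_{2v}\le6\epsilon\Psi$. It also has $d_0\le\Psi$. By lemma \ref{lem:cascade} and \eqref{eq:D}, after step 3 it has
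\[
D\le7\epsilon\Psi+2v/R^8\le7\epsilon\Psi+n/R^9 .
\]
This step has $O(m)\le R$ passes, with gaps at most $2n/R^2$, so lemma \ref{lem:crowded} applies with $r=n$. With \eqref{eq:far}, it gives $\Phi_n\le3\epsilon\Psi+2\epsilon\Psi$ at the end. Misplaced zeros below $\tau+n$ have weight $1$, so at the end
\[
\Phi\le D+\Phi_n\le12\epsilon\Psi+n/R^9 .
\]
The same bound holds for the ones, and the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem 5]
We claim that $\Psi\le n/R^6$ at the start of each scale $n$, and that $\Psi\le n/R^8$ at its end. At the first scale there is only one block, so $\Psi\le N\le N'/R^6$. Given the bound at the start of a scale, lemma \ref{lem:round} preserves it from round to round, and after $100$ rounds
\[
\Psi\le(24\epsilon)^{100}\,n/R^6+4n/R^9\le n/R^8,
\]
because $\epsilon^{100}=O(R^{-5/2})$.

Now replace $n$ by $n/R$. A position in block $b$ moves to block $Rb+a$ for some $0\le a<R$. The ancestors of this index are $R$ times the ancestors of $b$, together with $Rb$ if $a\ne0$. A multiple $Rb'$ exceeds the new value of $b_0$ exactly when $b'$ exceeds the old one. So each weight grows by a factor of at most $K$, and the next scale starts with $\Psi\le Kn/R^8\le(n/R)/R^6$. This proves the claim. At the end of the scale $n=R^6$ we have $\Psi<1$, so the array is sorted.

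There are $O(\log N/\log\log N)$ scales, and each uses $O(m+\log_RN')=O(\log N/\log\log N)$ passes. All gaps at scale $n$ lie in $[n/R^{11},n]$, so the sequence is $12$-nearly decreasing.
\end{proof}

The only non-explicit choices in this construction are the $O(\log N)$ applications of lemma \ref{lem:expander}. If they are made at random, then with probability $1-O(\log N/N)$ the resulting sequence sorts all inputs.

\section*{Appendix: Proof of the upper bound in theorem 3}

\begin{proof}
We use the classical fact that sorting the $h$-chains of a $g$-sorted array leaves it $g$-sorted \cite[Section 5.2.1]{Knuth}. Consequently, if every integer $\ge F$ is a nonnegative integer combination of earlier gaps, a pass with gap $h$ makes at most $N(1+F/h)$ comparisons. Integers $\ge N$ may be counted among the earlier gaps for free. Put
\[
C=N^{1/(\sqrt p-2)},\qquad Z=\log^4N,\qquad H_i=ZC^{\sqrt i-2}\quad(4\le i\le p+3),
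\]
and note that $H_i\le ZN^2$. For $5\le i\le p+3$, choose a prime $g_i\in[H_i,2H_i]$ uniformly and independently. Our gap sequence consists of the distinct $g_i<N$ in decreasing order, followed by $1$. It has at most $p$ terms.

Fix $i\ge4$ with $(1+\sqrt i)^2\le p+3$, and put $A=CH_i$. We claim that with probability at least $1-1/(2p)$, every integer beyond $A(\log N)^{O(1)}$ is a nonnegative combination of the $g_l$ with $l>i$.

Condition on $P=g_{i+1}$, and let $I$ be the nonempty set of integers $l$ with $i+2\le l\le(1+\sqrt i)^2$. We have $A/H_l=C^{1+\sqrt i-\sqrt l}$ and
\[
\sum_{i<l\le(1+\sqrt i)^2}(1+\sqrt i-\sqrt l)\ \ge\ \int_i^{(1+\sqrt i)^2}(1+\sqrt i-\sqrt t)\,dt-1\ =\ \sqrt i-\frac23 .
\]
So the product of $A/H_l$ over $I\cup\{i+1\}$ is at least $C^{\sqrt i-1}=A/Z$. The product over $I$ alone is therefore at least $H_{i+1}/Z\ge P/(2Z)$. Put $Q_l=\min(P,\lceil2ZA/H_l\rceil)$, so that $\prod_{l\in I}Q_l\ge P$. Let $X$ be the set of residues modulo $P$ of the sums
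\[
\sum_{l\in I}n_lg_l\qquad(0\le n_l<Q_l).
\]
Each of these sums is at most $4pZA$.

The interval $[H_l,2H_l]$ contains $\Omega(H_l/\log N)$ primes, and at most $3H_l/P$ integers from any residue class modulo $P$. Two distinct coefficient vectors differ modulo $P$ in some coordinate, so they give the same residue with probability $O(\log N/P)$. There are at least $P$ vectors. Hence the expected proportion of ordered pairs of vectors, equal or not, that give the same residue is $O(\log N/P)$. By Markov's inequality and the Cauchy--Schwarz inequality, with probability at least $1-1/(2p)$ we have $|X|=\Omega(P/(p\log N))$. In particular $|X|\ge2$, since $P\ge Z$ and $p\le\log^2N$.

By the Cauchy--Davenport theorem \cite{TV}, the sums of $k$ elements of $X$ cover at least $\min(P,k(|X|-1)+1)$ residues. So they cover all residues for some $k=O(p\log N)$. Adding multiples of $P$ gives every integer $\ge4kpZA$, which proves the claim.

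There are at most $p$ values of $i$, so we can fix primes for which all these conclusions hold. Consider a gap $h$. Let $i$ be the largest index with $H_i\le h$, or let $i=4$ if $h=1$. Then $H_i\le Zh$, and every $g_l$ with $l>i$ exceeds $h$. If $(1+\sqrt i)^2\le p+3$, the claim bounds the cost of this pass by $NC(\log N)^{O(1)}$. Otherwise $h\ge C^{\sqrt i-2}\ge C^{\sqrt p-3}=N/C$, and the cost is at most $N(1+C)$. Summing over the passes completes the proof.
\end{proof}

\end{document}
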